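\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\MI}{\mathrm I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\cost}{cost}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
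\numberwithin{equation}{section}
\begin{document}

\title{The Kahn--Kalai Theorem with Constant One:\\ Domination without Thinning via Planted Posteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fang and Wang recently proved that a thinned spread set is dominated by a product measure. We find the asymptotically optimal density at which the whole set is dominated, up to a small error. As a consequence, every increasing family whose minimal members have size at most $\ell$ satisfies $p_c\le(1+o(1))\,q\ln\ell$, where $q$ is its expectation threshold. The constant $1$ is best possible.
\end{abstract}

\section{Introduction}

Kahn and Kalai \cite{kk} conjectured that the threshold of an increasing family exceeds its expectation threshold by at most a logarithmic factor. Following the work on sunflowers in \cite{alwz}, Talagrand's fractional form of the conjecture \cite{talagrand} was proved in \cite{fknp}. Park and Pham \cite{pp} then proved the conjecture itself: $p_c\le Kq\log_2\ell$. The constant was lowered to $48$ in \cite{bell}, to $4.5$ in \cite{pv}, and to about $3.998$ for large $\ell$ in \cite{tv}. The coupon collector problem shows that nothing better than $q\ln\ell$ can hold. The gap matters in applications, since an unspecified constant gives the order of a threshold but never its asymptotic value.

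Talagrand's program has advanced quickly this year. Li \cite{li} solved the fractional discrete convexity problem, and the fractional and integral expectation thresholds are now known to be comparable \cite{openai,fp}. Fang and Wang \cite{fw} used Li's kernel to prove the thinning conjecture. Their theorem implies that a random set of density $Sq$ can be made to contain all but a fraction $1/(1+S)$ of any $q$-spread set. For the coupon collector the missing fraction is $e^{-S}$.

We prove that $e^{-(1-o(1))S}$ is attained for every spread set, and we deduce the Kahn--Kalai theorem with its sharp constant. Unlike the Park--Pham bound, the result is precise enough to recover Kahn's asymptotic solution of Shamir's problem \cite{kahn}.

\subsection{Definitions and the Main Results}

Let $\mu_p$ be the product measure of density $p$ on $2^{[N]}$, and let $\Ucal\ne\varnothing,2^{[N]}$ be increasing. Its threshold $p_c(\Ucal)$ solves $\mu_p(\Ucal)=1/2$. A family $\mathcal C$ \emph{covers} $\Ucal$ if each member of $\Ucal$ contains a member of $\mathcal C$, and the \emph{weight} of $\mathcal C$ at $q$ is $\sum_{I\in\mathcal C}q^{|I|}$. The expectation threshold $q(\Ucal)$ is the largest $q$ at which some cover has weight at most $1/2$.

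\begin{definition}[Spreadness and approximate domination]
A random set $J\subseteq[N]$ is \emph{$q$-spread} if $\Pp(I\subseteq J)\le q^{|I|}$ for all $I$. Given $q$, let $W_s$ be a Poisson configuration with $\Poi(sq)$ points at each site of $[N]$, independent of the other random sets in the same expression. Its support has law $\mu_p$ with $p=1-e^{-sq}$. We write $+$ for superposition.

A \emph{test function} is a function $f$ of the support such that $0\le f(A+j)-f(A)\le1$ for all $A,j$. We write $Y\preceq_\delta Y'$ if $\E f(Y)\le\E f(Y')+\delta$ for every test function $f$.
\end{definition}

Indicators of increasing families are test functions. Errors add along a chain of relations $\preceq$, and a relation is preserved by adding an independent configuration to both sides.

\begin{theorem}[Domination without thinning]\label{thm:dom}
For every $\eps>0$ there is $S_0$ such that, for all $N$, all $q>0$, all $S\ge S_0$ and every $q$-spread $J$,
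\[
J+W_S\preceq_\delta W_{(1+\eps)S},\qquad \delta=e^{-(1-\eps)S}\,\E|J|.
\]
\end{theorem}

\begin{theorem}[The sharp constant]\label{thm:kk}
For every $\eps>0$ there is $\ell_0$ with the following property. Let $\ell\ge\ell_0$, let the minimal members of $\Ucal$ have size at most $\ell$, and let $q>q(\Ucal)$. Then $\mu_p(\Ucal)\ge1-\eps$ whenever $1-p\le\ell^{-(1+\eps)q}$. In particular, uniformly in $N$ and $\Ucal$,
\[
p_c(\Ucal)\le(1+o(1))\,q(\Ucal)\ln\ell\qquad(\ell\to\infty).
\]
\end{theorem}

In applications the sharp spread bound often holds only for small sets. This is enough.

\begin{corollary}\label{cor:local}
Fix $K\ge1$ and $\beta,\eps>0$. Let $J\in\Ucal$ be $Kq$-spread with $|J|\le\ell$, and suppose that $\Pp(I\subseteq J)\le q^{|I|}$ whenever $|I|\le\beta\ell$. Then the support of $W_{(1+\eps)\ln\ell}$ lies in $\Ucal$ with probability $1-o(1)$ as $\ell\to\infty$.
\end{corollary}

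For example, fix $r$ and let $J$ be a uniform perfect matching of the complete $r$-graph on $n$ vertices. A matching with $t$ edges lies in $J$ with probability $\prod_{i<t}\binom{n-ri-1}{r-1}^{-1}$. So the corollary applies with $q=(1+\eps)/\binom{n-1}{r-1}$, a constant $K$ and a small $\beta$. It shows that perfect matchings appear at density $(1+o(1))\ln n/\binom{n-1}{r-1}$, which is the theorem of \cite{kahn}.

\begin{remark}[Optimality]
Let $J$ be a uniform transversal of $\ell$ disjoint blocks of size $m$, and put $q=1/m$. Then $J$ is $q$-spread, while $W_s$ misses $\ell e^{-s}$ blocks on average. Hence the exponent in Theorem~\ref{thm:dom} is optimal. The family $\Ucal$ of sets meeting every block has $q(\Ucal)\le1/m$, and $p_c(\Ucal)\sim(\ln\ell)/m$ when $m\gg\ln\ell\to\infty$. Hence the constant in Theorem~\ref{thm:kk} is optimal.
\end{remark}

The proof removes the points of $J$ from $J+W_S$ one site at a time, as in \cite{lss}, and pays for each removal with extra Poisson intensity. The price is governed by the posterior law of $J$; this planted viewpoint comes from \cite{mnsz}. Section~\ref{sec:ld} shows that a site which is cheap at a constant noise level is also cheap at level $S$, except with probability $e^{-(1-o(1))S}$. Section~\ref{sec:tower} splits $J$ into layers so that each site is expensive in boundedly many of them. Section~\ref{sec:few} shows that almost every point of each layer can be removed.

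The plan of absorbing conditionally spread layers into one reserve of noise is due to Tran \cite[Section 4]{tran}, who conjectured a domination statement with unspecified constants for this purpose. Our decompositions are in the spirit of \cite{eldan,kz}. We do not use the kernel of \cite{li,fw}.

\section{The Poisson Approximation}

We write $H$, $\MI$ and $D$ for entropy, mutual information and relative entropy, with natural logarithms. Their conditional versions are averaged over the conditioning. We often use the variational formula $\ln\pi(e^\xi)=\max_{\pi'}[\pi'(\xi)-D(\pi'\|\pi)]$. Until Section~\ref{sec:proof}, fix $\eps\in(0,1/10)$ and put
\[
g=24/\eps,\qquad G=2g,\qquad \psi(x)=x\ln x-x+1,\qquad \phi(x)=\max_{F\le2}\,(xF-F^2/2).
\]
On $[0,\infty)$ the function $\phi$ is convex, increasing and $2$-Lipschitz, and $\phi(x)=x^2/2$ for $x\le2$.

The first lemma says that a short time slice of a configuration with small relative entropy is nearly a mixed Poisson process.

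\begin{lemma}[A nearly Poisson slice]\label{lem:cox}
Let $\Xi$ be a random configuration on a space with a finite measure $m$. Suppose that, given a $\sigma$-field $\M_0$, its relative entropy with respect to $\Poi(Tm)$ is at most $KT$. Give its points independent uniform times in $[0,T]$, and let $\M_t$ be generated by $\M_0$ and the points up to time $t$. Let $(T-t)\lambda_tm$ be the mean measure of the later points given $\M_t$. Let $4u\le\tau<T$, and put $K'=K/(1-\tau/T)$. Then there is $s\in[\tau/2,\tau]$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\E\int\psi(\lambda_t)\,dm\le K'$ for all $t\le s$;
\item $\E\int(\sqrt{\lambda_s}-\sqrt{\lambda_{s-u}})^2\,dm\le4uK'/\tau$;
\item given $\M_{s-u}$, the points with times in $(s-u,s]$ have relative entropy at most $4u^2K'/\tau$ with respect to $\Poi(u\lambda_{s-u}m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The times are uniform, so $\lambda_t$ is a martingale and is the conditional intensity of the process. By the Girsanov formula for point processes \cite{jacod} (see also \cite{kl}), the relative entropy on a time interval with respect to a Poisson process, whose intensity $\lambda^*$ is known at the start of the interval, equals $\E\iint\lambda^*\psi(\lambda_t/\lambda^*)\,dm\,dt$.

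Put $\varphi(t)=\E\int\psi(\lambda_t)\,dm$. Then $\varphi$ is nondecreasing and $\int_0^T\varphi\le KT$, which gives (a). Among at least $\tau/4u$ disjoint intervals of length $u$ in $[\tau/2,\tau]$, one satisfies $\varphi(s)-\varphi(s-u)\le4uK'/\tau$. For $t\ge s-u$ the martingale property gives
\[
\varphi(t)-\varphi(s-u)=\E\int\lambda_{s-u}\,\psi(\lambda_t/\lambda_{s-u})\,dm.
\]
This proves (c). It also proves (b), because $\psi(x)\ge(\sqrt x-1)^2$.
\end{proof}

\section{The planted posterior and its pieces}\label{sec:pieces}

Let $A$ be a random set with an arbitrary law $\nu$, let $w$ be large, and put $Z=A+W_w$. Points at the same site are regarded as distinct. Given $Z$, the planted points form a subset of $Z$ with law
\[
\pi_Z(A)=\nu(A)(wq)^{-|A|}/L(Z).
\]
Here $\nu$ is evaluated at the set of sites of $A$, and is zero if a site is repeated. The normalizer $L$ is the density of $Z$ with respect to $W_w$, so $\E\ln L(Z)\ge0$.

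A \emph{piece} is a pair $(\pi,P)$, where $\pi$ is a probability measure on subsets of $Z$ that all contain $P$. We call the points of $P$ \emph{pinned}. Put $y_i=w\,\pi(i\in A)$ for $i\in Z\setminus P$, and $y_i=0$ for $i\in P$. Define
\[
\Theta(\pi,P)=\frac1w\sum_{i\in Z}\phi(y_i)+3|P|+G\bigl(H(\pi)+|P|\ln w\bigr).
\]
For each $Z$, write $\pi_Z$ as a finite mixture of pieces so that the average of $\Theta$ is as large as possible. A maximizer exists by compactness and Carath\'eodory's theorem. We average it over permutations of the points at each site. This defines a random piece $\Ecal=(Z,\pi,P)$, drawn given $(Z,A)$, such that $A$ has law $\pi$ given $\Ecal$.

\begin{lemma}[Stability of a piece]\label{lem:stable}
Every piece in the mixture has $y_i\le1$ for all $i$. Moreover, let $I\subseteq Z\setminus P$, and let $v$ vanish on $P\cup I$ and satisfy $|v_i|\le1/G$. Put $\xi=\sum_iv_i(\one_{i\in A}-y_i/w)$. Then
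\begin{equation}\label{eq:stable}
\pi\bigl(\one_{I\subseteq A}\,e^{\xi}\bigr)\le w^{-|I|}\exp\Bigl(\frac G{2w}\sum_iv_i^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi'\ll\pi$ be supported on sets containing $I$, and put $y_i'=w\pi'(i\in A)$. Split off the piece $(\pi',P\cup I)$ with an infinitesimal weight. The average of $\Theta$ cannot increase, so
\[
\frac1w\sum_{i\notin P\cup I}\bigl[\phi(y_i')-\phi(y_i)-\phi'(y_i)(y_i'-y_i)\bigr]\le G\bigl(D(\pi'\|\pi)-|I|\ln w\bigr).
\]
Here we dropped from the left side the terms $3-\phi(y_i)/w-\phi'(y_i)(1-y_i/w)\ge0$ with $i\in I$. The brackets are nonnegative, so the choice $I=\{i\}$, $\pi'=\pi(\cdot\mid i\in A)$ gives $y_i\le1$.

Now take $F=y_i+Gv_i\le2$ in the definition of $\phi(y_i')$. The $i$th bracket is then at least $Gv_i(y_i'-y_i)-G^2v_i^2/2$. Hence
\[
\pi'(\xi)-D(\pi'\|\pi)\le-|I|\ln w+\frac G{2w}\sum_iv_i^2,
\]
and maximizing over $\pi'$ gives \eqref{eq:stable}.
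\end{proof}

Fix $\rho\in(0,1/2)$ with $\psi(\rho)\ge(1-\eps)/(1-3\eps/4)$, and put $\chi(\omega)=\min\{|\ln\omega|,\ln^2\omega\}$. We write $\omega^A=\prod_{i\in A}\omega_i$. The next lemma controls a piece after its points are reweighted and some are forbidden. The bound on $|B|$ is the source of the constant $1$.

\begin{lemma}[Reweighting a piece]\label{lem:reweight}
There is $a=a(\eps)$ such that the following holds for large $w$. Let $(\pi,P)$ be a piece in the mixture, and let $j\in B\subseteq Z\setminus P$ with $|B|\le(1-\eps/2)w$. Let $\omega_i\in[\rho,w^2]$, with $\omega_i=1$ on $B$, and put $b_i=1+a\,\omega_i\chi(\omega_i)/w$. Then, for every $M>1$,
\[
\pi\bigl(\one_{j\in A}\,\omega^A\bigr)\le\frac4{\eps^2w}\Bigl(My_j+\frac2{\ln M}\Bigr)\,\pi\bigl(\one_{A\cap B=\varnothing}\,\omega^A\,b^{Z\setminus A}\bigr).
\]
\end{lemma}

\begin{proof}
The points of $P$ contribute the same factor to both sides, so we ignore them. Put $v_i=\ln\omega_i$. Call $i$ \emph{small} if $|v_i|\le1/(2G)$, and \emph{large} otherwise. Define $\xi$ as in Lemma~\ref{lem:stable}, using only the small points. Then $\omega^A$ is a constant multiple of $Y=e^\xi\prod_{i\in A\text{ large}}\omega_i$. Put $\omega_i^+=\omega_i(1+|v_i|)$ and
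\[
\mathcal R=\exp\Bigl(\frac{2G}w\sum_{\text{small}}v_i^2\Bigr)\prod_{\text{large}}\Bigl(1+\frac{\omega_i^+}w\Bigr).
\]
We have $Y\ln^+Y\le(e^\xi+e^{2\xi})\sum_I\prod_{i\in I}\omega_i^+$, where $I$ ranges over the sets of large points of $A$. Applying \eqref{eq:stable} to each $I\cup\{j\}$ gives $\pi(\one_{j\in A}Y\ln^+Y)\le2\mathcal R/w$. Splitting according to whether $Y\le M$, we get
\begin{equation}\label{eq:numer}
\pi(\one_{j\in A}Y)\le\frac{\mathcal R}w\Bigl(My_j+\frac2{\ln M}\Bigr).
\end{equation}

Since $y_i\le1$, the event $A\cap B=\varnothing$ has probability at least $\eps/2$. Let $\pi'$ be $\pi$ conditioned on this event. Its marginals are at most $\tau=2/(\eps w)$. By \eqref{eq:stable} for $-v$ and the variational formula, $\pi'(\xi)\ge\ln(\eps/2)-\frac G{2w}\sum_{\text{small}}v_i^2$. Jensen's inequality now gives
\[
\pi\bigl(\one_{A\cap B=\varnothing}\,Y\,b^{Z\setminus A}\bigr)\ge\frac{\eps^2}4\prod_{\text{small}}b_i^{1-\tau}e^{-Gv_i^2/2w}\prod_{\text{large}}b_i^{1-\tau}\rho^{\tau}.
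\]
For large $w$ we have $b_i\le w^3$, and so $b_i^{1-\tau}\ge1+a\,\omega_i\chi(\omega_i)/(2w)$. If $a$ is large enough in terms of $\eps$, this is at least $e^{5Gv_i^2/2w}$ for small $i$, and at least $\rho^{-\tau}(1+\omega_i^+/w)$ for large $i$. The right side above is therefore at least $\eps^2\mathcal R/4$. Combine this with \eqref{eq:numer}.
\end{proof}

\section{Removing one site}\label{sec:ld}

It is essential that the constant $C_1$ below does not depend on $w$.

\begin{proposition}[The price of a removal]\label{prop:site}
There is $C_1=C_1(\eps)\ge1$ such that the following holds when $w$ is large in terms of $\eps$, $S$ is large in terms of $\eps$ and $w$, and $q\le1/(4C_1)$. Let $A\sim\nu$, let $j$ be a site, and let $\vartheta\in[0,1]$. Let $\Gcal$ be a family of sets containing $j$ such that, in the model of Section~\ref{sec:pieces}, the planted point at $j$ satisfies
\begin{equation}\label{eq:good}
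\Pp(j\notin P,\ y_j\le\vartheta\mid A)\ge1/2\qquad\text{whenever }A\in\Gcal.
\end{equation}
Put $A^-=A\setminus\{j\}$ if $A\in\Gcal$, and $A^-=A$ otherwise. Put $c=\eps+C_1\vartheta$, and let $\Pi$ consist of $\Poi(2cq)$ independent points at $j$. Then
\[
A+W_S\preceq_\delta A^-+W_S+\Pi,\qquad\delta=\nu(\Gcal)\,e^{-(1-3\eps)S}.
\]
\end{proposition}

\begin{proof}
For a configuration $z$ with no point at $j$, put
\[
\alpha_t(z)=\Pp(A\in\Gcal,\ A^-+W_t=z),\qquad\beta_t(z)=\Pp(A+W_t=z).
\]
Let $\mathcal B$ be the set of such $z$ with $\alpha_S(z)>cq\beta_S(z)$. We claim that $\alpha_S(\mathcal B)\le\delta$.

The claim implies the proposition. Indeed, let $f$ be a test function and $\nabla f(z)=f(z+j)-f(z)$. For $z$ as above we have $\beta_S(z)\le\Pp(A^-+W_S=z)$. Therefore
\[
\E f(A+W_S)-\E f(A^-+W_S)=\sum_z\alpha_S(z)\nabla f(z)\le\delta+cq\,\E\nabla f(A^-+W_S).
\]
Adding $\Pi$ gains $(1-e^{-2cq})\,\E\nabla f(A^-+W_S)$, and $1-e^{-2cq}\ge cq$.

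Suppose that the claim fails. Let $Q$ be the law of $(A,W_S)$ conditioned on $A\in\Gcal$ and $A^-+W_S\in\mathcal B$. Under $Q$, the relative entropy of the noise given $A$ is at most $(1-3\eps)S$. Apply Lemma~\ref{lem:cox} with $T=S$, $\tau=\eps S$ and $u=2w/\rho$. Here $m$ is $q$ times counting measure, and $K'\le1-2\eps$. With $h_t(z)=\Pp(z+W_{S-t}\in\mathcal B)$ and $z_t=A^-+W_t$, the intensity is
\[
\lambda_t(i)=h_t(z_t+i)/h_t(z_t).
\]
Let $s$ be the time given by the lemma. Write $[x]$ for the point of $[\rho,w^2]$ nearest to $x$.

\smallskip\noindent\emph{Step 1: an experiment.}
Fix $z$ with $h_s(z)>0$ and $\alpha_s(z)>0$. Give each point $i\in z$ the weight $\omega_i=[h_s(z)/h_s(z-i)]$, and put $\lambda(i)=h_s(z+i)/h_s(z)$ for each site $i$. Let $\pi^*$ be the posterior on subsets of $z+j$ at noise level $s$. Perform the following steps.
\begin{itemize}
\item Draw $A\sim\pi^*$.
\item Select each $i\in(z+j)\setminus A$ independently with probability $p_i=w/(s\omega_i)$, where $\omega_j=1$.
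\item At each site $i$, add $\Poi(wq(1-\lambda(i)/\rho)_+)$ \emph{virtual} points, each of weight $1$.
\item Let $Z$ consist of $A$, the selected points and the virtual points. Draw a piece $(\pi,P)$ given $(Z,A)$ by the rule of Section~\ref{sec:pieces}.
\end{itemize}
Condition on $Z$, on which points are virtual, and on the piece. By Bayes' rule, the law of $A$ is then proportional to $\pi(A)\omega^A$ on the sets without virtual points.

Let $\mathcal S$ be the event that the following three conditions hold, where $K=K(\eps)$ is chosen in Step 2:
\begin{enumerate}[label=(\roman*)]
\item the point $j$ lies in $Z\setminus P$, and $y_j\le\vartheta$;
\item there are at most $(1-\eps/2)w-1$ virtual points;
\item $\sum_{i\in z\setminus Z}\chi(\omega_i)\le Ks$.
\end{enumerate}
This event is determined by the conditioning above. Define
\[
\Xi=b^{Z\setminus A}\exp\Bigl(-\frac{4a}s\sum_{i\in z\setminus Z}\chi(\omega_i)\Bigr).
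\]
Given $A$, each $i\in z\setminus A$ contributes an independent factor of mean
\[
p_i+a\chi(\omega_i)/s+(1-p_i)e^{-4a\chi(\omega_i)/s},
\]
which is at most $1$ for large $s$. On $\mathcal S$, apply Lemma~\ref{lem:reweight} with $B$ consisting of $j$ and the virtual points. With $c_*=4\eps^{-2}e^{4aK}(M\vartheta+2/\ln M)$, we obtain
\[
\Pp(j\in A,\ \mathcal S)\le\frac{c_*}w\,\E\bigl[\Xi\,\one_{j\in Z\setminus A}\bigr]\le\frac{c_*}s\,\pi^*(j\notin A).
\]
Now $\alpha_s(z)$ and $\beta_s(z)$ are the same multiple of $sq\,\pi^*(\Gcal)$ and $\pi^*(j\notin A)$ respectively. Hence
\[
\alpha_s(z)\,\Pp(\mathcal S\mid A\in\Gcal)\le c_*q\,\beta_s(z).
\]
Under $Q$, the law of $A$ given $z_s=z$ is $\pi^*(\cdot\mid\Gcal)$. So we may run the last three steps of the experiment under $Q$, with $z=z_s$. Multiplying the last inequality by $h_s(z)$ and summing over $z$ gives
\begin{equation}\label{eq:QS}
Q(\mathcal S)\,\alpha_S(\mathcal B)\le c_*q\,\beta_S(\mathcal B),\qquad\text{and so}\qquad Q(\mathcal S)<c_*/c.
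\end{equation}

\smallskip\noindent\emph{Step 2: the experiment often succeeds.}
We show that $Q(\mathcal S)\ge\eps/4$. Write $\lambda=\lambda_s$ and $\lambda'=\lambda_{s-u}$. Under $Q$ we may make the selection by taking the points with times in $(s-u,s]$, and keeping each with probability $w/(u\omega_i)\le1/2$.

Compare this with an \emph{ideal} experiment. In it the slice $(s-u,s]$ is $\Poi(u\lambda'm)$, each $\omega_i$ is replaced by $[\lambda'(i)]$, and the virtual points use $\lambda'$ in place of $\lambda$. The two experiments differ by $o(1)$ in total variation as $S\to\infty$, for the following reasons.

First, changing the keeping probabilities costs a squared Hellinger distance of order at most $\sum_i(\omega_i^{-1/2}-[\lambda'(i)]^{-1/2})^2$, summed over the slice. By Mecke's formula, the mean of this sum is
\[
u\,\E\int\lambda\bigl([\lambda]^{-1/2}-[\lambda']^{-1/2}\bigr)^2dm\le C(\eps,w)\,\E\int(\sqrt\lambda-\sqrt{\lambda'})^2dm=o(1),
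\]
where we used (b). Second, changing the virtual intensity costs at most
\[
C(\eps,w)\,\E\int_{\{\lambda\wedge\lambda'<\rho\}}|\sqrt\lambda-\sqrt{\lambda'}|\,dm.
\]
This is $o(1)$ by Cauchy--Schwarz, (a) and (b). Third, changing the slice costs $o(1)$ by (c) and Pinsker's inequality.

By (a) and Markov's inequality, the event $\int\psi(\lambda')\,dm\le1-\eps$ has probability at least $\eps$. Condition on $\M_{s-u}$ within this event. In the ideal experiment, $Z\setminus A$ is Poisson with intensity $w\max\{1,\lambda'/w^2\}m$. This is within $1/w$ of $W_w$ in total variation, so (i) has probability at least $1/2-1/w$ by \eqref{eq:good}. The number of virtual points is Poisson with mean at most $w(1-\eps)/\psi(\rho)\le(1-3\eps/4)w$. Thus, for large $w$, conditions (i) and (ii) hold together with probability at least $2\eps/5$.

Finally, Mecke's formula and (a) give
\[
\E\sum_{i\in W_s}\chi(\omega_i)=s\,\E\int\lambda\,\chi([\lambda])\,dm\le C(\eps)s,
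\]
because $\lambda\chi([\lambda])\le C(\eps)\psi(\lambda)$. With $K=10C(\eps)/\eps$, condition (iii) fails with probability at most $\eps/10$. Hence $Q(\mathcal S)\ge\eps/4$ for large $S$.

Choose $M=M(\eps)$ with $32\eps^{-3}e^{4aK}/\ln M\le\eps$, and put $C_1=16\eps^{-3}e^{4aK}M$. Then $c_*/c\le\eps/4$, which contradicts \eqref{eq:QS}.
\end{proof}

\section{The layers}\label{sec:tower}

In this section and the next, $X$ is $e^{-\eps}q$-spread, $q<1$, and $n=\E|X|>0$. We will construct finite $\sigma$-fields $\F_0\supseteq\dots\supseteq\F_R$ and sets $X=X_0\supseteq\dots\supseteq X_R$, with $X_r$ measurable with respect to $\F_r$. For $r\ge1$ put
\[
L_r=X_{r-1}\setminus X_r,\qquad x_r(i)=\Pp(i\in L_r\mid\F_r)/q,\qquad\Phi_r=q\,\E\sum_i\phi(x_r(i)).
\]
Let $A$ be a random set, $P\subseteq A$ a random subset, and $F\colon[N]\to[0,2]$ a random function. At level $r$, define
\begin{align*}
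\gain_A(P,F)&=\E\Bigl[\sum_{i\in A\setminus P}F_i+3|P|-\frac q2\sum_iF_i^2\Bigr],\\
\cost_A(P,F)&=\MI(A;P,F\mid\F_r)-\E|P|\ln(1/q).
\end{align*}

\begin{proposition}[Regular layers with bounded overlap]\label{prop:tower}
For each $\theta\in(0,1)$ there is $k=k(\eps,\theta)$ such that, for all $R\ge1$ and $\zeta>0$, the construction can be carried out with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\E|X_R|\le2^{-R}n$.
\item Almost surely, each site $i$ has $x_r(i)>\theta$ for at most $k$ values of $r$.
\item For every $r$, and every $(P,F)$ on any extension of the probability space with $P\subseteq L_r$,
\[
\gain_{L_r}(P,F)\le\Phi_r+g\cost_{L_r}(P,F)+\zeta n.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $k\ge2$ with $2^{2-k}\le\eps\theta/4$. Start with $\F_r$ trivial and $X_r=\varnothing$ for $r\ge1$. At all times $\F_0$ is generated by $X$ and $\F_1$. We use two operations, each of which only enlarges the $\sigma$-fields and the sets.

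\emph{Refining.} Suppose that $(P,F)$ violates (iii) at level $r$. By rounding, we may assume that $F$ takes finitely many values. We may also assume that $(P,F)$ is conditionally independent of $\F_0$ given $(L_r,\F_r)$. Adjoin $(P,F)$ to $\F_0,\dots,\F_r$, and add $P$ to $X_r$.

\emph{Closing.} Let $H_r$ be the set of sites $i$ for which $\Pp(i\in X_{r-1}\mid\F_r)>\theta q$ has held at some stage so far. Put $H_r^*=\bigcup_{t\ge r+k}H_t$. For every $r\ge1$, adjoin $X\cap H_r^*$ to $\F_r$ and add it to $X_r$. This preserves the nesting.

At the start, and after each refinement, we repeat closing until nothing changes. This takes finitely many steps because the space is finite. We track
\[
n_r=\E|X_r|,\qquad\Psi_r=\Phi_r+3n_r,\qquad\kappa_r=\MI(X;\F_r)-n_r\ln(1/q).
\]
We have $\Psi_r\le3n_{r-1}$. Spreadness gives $\MI(X;\F_r)\ge n_r\ln(e^\eps/q)$, that is, $\kappa_r\ge\eps n_r$. Since $\phi$ is convex, increasing and $2$-Lipschitz, no operation decreases $\Psi_r$.

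A refinement at level $r$ increases $\Psi_r$ by at least $\gain-\Phi_r>g\cost+\zeta n$. By data processing, it increases $\kappa_r$ by at most $\cost$. It does not change $\kappa_t$ for $t\ne r$.

A closing step reveals at level $r$ a subset $P$ of the sites $B$ that have newly entered $H_r^*$. The conditional entropy of $P$ is at most $\E|P|\ln(1/q)+q\E|B|$. So all closing steps together increase $\kappa_r$ by at most $q\E|H_r^*|$. Along the construction, $\Pp(i\in X_{t-1}\mid\F_t)$ is a submartingale. Doob's inequality therefore gives $q\E|H_t|\le n_{t-1}/\theta$.

After $N_r$ refinements at level $r$, these estimates yield
\[
N_r\zeta n+g\eps\,n_r\le3n_{r-1}+\frac g\theta\sum_{t\ge r+k-1}n_t.
\]
The right side is bounded, so the process stops, and then (iii) holds. Let $M=\max_{0\le r\le R}2^rn_r$. If the maximum were attained at some $r\ge1$, the display would give $M\le M/4+2^{2-k}M/(\eps\theta)\le M/2$. Hence $M=n$, which proves (i).

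Finally, suppose that $x_t(i)>\theta$. Then $i\in H_t$, and closing forces $x_r(i)=0$ for all $r\le t-k$. This proves (ii).
\end{proof}

\section{Almost every point can be removed}\label{sec:few}

Fix the layers of Proposition~\ref{prop:tower}, a level $r$, and a deterministic set $\Omega\subseteq[N]$. Let $A$ be an $\F_0$-measurable set with
\[
L_r\cap\Omega\subseteq A\subseteq X\setminus X_r.
\]
Define $d\in[0,1]$ by $\E|A\setminus(L_r\cap\Omega)|=dn$. Put $\Phi=q\,\E\sum_{i\in\Omega}\phi(x_r(i))$ and $\Delta=(\zeta+d\ln(e/d))n$. In this section $C$ depends only on $\eps,\theta,R$. The notation $o(n)$ refers to $w\to\infty$, uniformly in $N,q,X,\Omega,A$ and $\zeta$.

\begin{lemma}[Perturbing a layer]\label{lem:perturb}
For every $(O,F)$ with $O\subseteq A$,
\[
\gain_A(O,F)\le\Phi+g\cost_A(O,F)+C\Delta.
\]
\end{lemma}

\begin{proof}
The assertion depends only on the joint law with $(A,\F_r)$. So we may take $(O,F)$ conditionally independent of $\F_0$ given $(A,\F_r)$. Put $O_t=O\cap L_t$ for $t\le r$. Let $\tilde F$ equal $F$ on $\Omega$ and $x_r\wedge2$ elsewhere. Then
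\[
\gain_A(O,F)-\Phi\le\gain_{L_r}(O_r,\tilde F)-\Phi_r+3dn.
\]

Let $Y=(O_1,\dots,O_r,F)$. On average at most $dn$ points of $O$ lie outside $L_r$, so $H(O_1,\dots,O_r\mid O)\le C\Delta$. The chain rule gives
\[
\MI(A;O,F\mid\F_r)+C\Delta\ge\MI(\F_0;Y\mid\F_r)=\sum_{t\le r}\MI(\F_{t-1};Y\mid\F_t).
\]
The term $t=r$ is at least $\MI(L_r;O_r,\tilde F\mid\F_r)$. For $t<r$, apply (iii) at level $t$ to $(O_t,x_t\wedge2)$, whose gain is at least $\Phi_t$. This shows that the $t$th term is at least $\E|O_t|\ln(1/q)-\zeta n$. Hence $\cost_{L_r}(O_r,\tilde F)\le\cost_A(O,F)+C\Delta$. Now apply (iii) at level $r$.
\end{proof}

On each atom of $\F_r$, apply Section~\ref{sec:pieces} to the conditional law $\nu$ of $A$. In the rest of this section all laws and information quantities are conditional on $\F_r$, while $\E$ also averages over $\F_r$. Define
\[
\Gamma=\E\Bigl[\frac1w\sum_{i\in Z}\phi(y_i)+3|P|\Bigr],\qquad\kappa=\MI(A;\Ecal\mid Z)-\E|P|\ln w.
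\]
The decomposition into pieces maximizes $\Gamma-G\kappa$. The next lemma shows that the pieces reveal nothing that Lemma~\ref{lem:perturb} does not already control.

\begin{lemma}[From pieces to layers]\label{lem:transfer}
We have $\Gamma\le\Phi+g\kappa+C\Delta+o(n)$.
\end{lemma}

\begin{proof}
Put $u=w^{1/5}$ and $\sigma=w^{-1/50}$. Rename the planted set $A'$, so that $Z=A'+W_w$. Give each noise point $i$ the mark $y_i'=y_i+\sigma\xi_i$, where the $\xi_i$ are independent standard Gaussians. Give it also an independent uniform time in $[0,w]$.

\smallskip\noindent\emph{Step 1: a slice of marked noise.}
Since $y_i\le1$, we have $\E\sum_Zy_i^2\le wn$. Also $H(P\mid A')\le n$. Let $\M_0$ be generated by $\F_r,A'$ and $P$. Given $\M_0$, the marked noise has relative entropy at most $n+wn/(2\sigma^2)$ with respect to $W_w$ with independent $N(0,\sigma^2)$ marks. Apply Lemma~\ref{lem:cox} with $T=w$ and $\tau=\sqrt w$, and put $\M=\M_{s-u}$.

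Given $\M$, let $q\Lambda_i$ be the mean number of later points at site $i$ per unit time. Let $\gamma_i$ be the mean law of their marks. It is the convolution of $N(0,\sigma^2)$ with a law on $[0,1]$, whose mean and variance we call $m_i$ and $V_i$.

If we erase the marks after time $s-u$, the relative entropy drops to at most $n+\tau n/(2\sigma^2)$. The later points alone account for at least $(w-\tau)q\,\E\sum_i\psi(\Lambda_i)$ of it. Thus
\begin{equation}\label{eq:Lambda}
q\,\E\sum_i\psi(\Lambda_i)=O\bigl(n\sigma^{-2}w^{-1/2}\bigr).
\end{equation}
Let $\mathcal P$ be the Poisson process with intensity $uq\gamma_i$ at each site $i$. By Lemma~\ref{lem:cox}(c) and \eqref{eq:Lambda}, the marked slice $(s-u,s]$ has relative entropy $o(n)$ with respect to $\mathcal P$, given $\M$.

\smallskip\noindent\emph{Step 2: resampling.}
Let $Z^*$ consist of $A'$ and the slice. Draw $A$ from the conditional law of $A'$ given $(\Ecal,Z^*)$, independently of everything else. This law is
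\[
\pi(A)(w/u)^{|A|}/L^*\qquad(A\subseteq Z^*).
\]
Then $(\Ecal,A)$ has the law of $(\Ecal,A')$, and $O=A\cap A'$ contains $P$. The normalizer $L^*$ is the density of $Z^*$ with respect to independent $(u/w)$-thinning of $Z$. Since $P\subseteq Z^*$ always, $\E\ln L^*\ge\E|P|\ln(w/u)$. Using also $\E\ln L(Z)\ge0$, we find
\[
\E\ln\frac{\Pp(A\mid\Ecal,Z^*)}{\nu(A)(uq)^{-|A|}}=\MI(A;\Ecal\mid Z)-\E\ln L(Z)-\E\ln L^*\le\kappa+\E|P|\ln u.
\]

Consider the pair (marked slice, $A$) given $\M$. As a reference, take the finite measure in which the slice has law $\mathcal P$ and each $A\subseteq Z^*$ has weight $\nu(A)(uq)^{-|A|}$. By Step 1 and the last display, the relative entropy is at most $\kappa+\E|P|\ln u+o(n)$.

Now keep only $O$, the sites of $A$, and the marks on $A\setminus O$. By Mecke's formula, the reference measure becomes $\nu(A)(uq)^{-|O|}\bigotimes_{i\in A\setminus O}\gamma_i$. Let $D'$ be the relative entropy of these marks with respect to $\bigotimes\gamma_i$, given $(\M,O,A)$. Data processing gives
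\[
\MI(A;\M,O)-H(O\mid\M)+\E|O|\ln(uq)+D'\le\kappa+\E|P|\ln u+o(n).
\]
As $P\subseteq O\subseteq A'$, we have $H(O\mid\M)\le\E|O\setminus P|\ln u+n/u$. Therefore every $\M$-measurable $F$ satisfies
\begin{equation}\label{eq:cost}
\cost_A(O,F)\le\kappa-D'+o(n).
\end{equation}

\smallskip\noindent\emph{Step 3: the gain.}
Put $\bar x_i=\Pp(i\in A\setminus O\mid\M)/q$. Let $F_i=m_i$ if $\bar x_i\le2$, and $F_i=2$ otherwise. The logarithmic moment generating function of $(y'-m_i)/g$ under $\gamma_i$ is at most $(V_i+\sigma^2)/g^2$. The variational formula thus gives
\[
\E\sum_{i\in A\setminus O,\ \bar x_i\le2}(y_i-m_i)\le gD'+\frac{2q}g\,\E\sum_iV_i+\sigma^2n.
\]
At the other sites we use $y_i\le1$ and $\bar x_i\le2\bar x_i-2$. Together these yield
\[
\E\Bigl[\sum_{i\in A\setminus P}y_i+3|P|\Bigr]\le\gain_A(O,F)+\frac q2\,\E\sum_i(m_i^2+V_i)+gD'+o(n).
\]
Next,
\[
q\,\E\sum_i\Lambda_i(m_i^2+V_i)\le\frac1w\,\E\sum_Zy_i^2\le n.
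\]
For $t\in[0,1]$ we have $(1-\Lambda)t\le\sigma\Lambda t+O(\sigma^{-2})\psi(\Lambda)$. So \eqref{eq:Lambda} lets us remove the factors $\Lambda_i$ at a cost $o(n)$. Since
\[
\Gamma=\E\Bigl[\sum_{A\setminus P}y_i+3|P|-\frac1{2w}\sum_Zy_i^2\Bigr],
\]
we conclude that $\Gamma\le\gain_A(O,F)+gD'+o(n)$. Lemma~\ref{lem:perturb} and \eqref{eq:cost} finish the proof.
\end{proof}

\begin{proposition}[Few exceptional points]\label{prop:few}
The expected number of $j\in A$ such that $j\in P$ or $y_j>x_r(j)+\theta$ is at most $C\Delta+o(n)$.
\end{proposition}

\begin{proof}
Put $F^0=(x_r\wedge2)\one_\Omega$ and
\[
\Gamma_0=\E\Bigl[\sum_{i\in A}F_i^0-\frac1{2w}\sum_{i\in Z}(F_i^0)^2\Bigr]\ge\Phi-\frac{2n}w.
\]
Comparison with the single piece $(\pi_Z,\varnothing)$ shows that $\Gamma-2g\kappa\ge\Gamma_0$. Eliminating $\kappa$ by Lemma~\ref{lem:transfer} gives $\Gamma-\Gamma_0\le C\Delta+o(n)$. On the other hand, conditioning on $\Ecal$ gives
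\[
\Gamma-\Gamma_0\ge\E|P|+\frac1{2w}\,\E\sum_{i\in Z\setminus P}(y_i-F_i^0)^2.
\]
Given $\Ecal$, each point of $Z\setminus P$ lies in $A$ with probability at most $1/w$. The result follows.
\end{proof}

\section{Proof of domination and of Theorem~\ref{thm:kk}}\label{sec:proof}

\begin{proposition}[One round]\label{prop:round}
There are $R\ge2$, $q_0$ and $S_0$, depending only on $\eps\in(0,1/10)$, with the following property. If $q\le q_0$, $S\ge S_0$ and $X$ is $e^{-\eps}q$-spread, then there is a random $X'\subseteq X$ such that
\[
\E|X'|\le2^{1-R}\E|X|,\qquad X+W_S\preceq_\delta X'+W_{S+8\eps R},\qquad\delta=e^{-(1-3\eps)S}\,\E|X|.
\]
\end{proposition}

\begin{proof}
Take $C_1$ from Proposition~\ref{prop:site}, and put $q_0=1/(4C_1)$ and $\theta=\eps/C_1$. Take $k$ from Proposition~\ref{prop:tower}, and an integer $R\ge C_1k/\eps$. We will choose $\zeta$ small, then $w$ large, and finally $S_0$ large. Build the layers and put
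\[
\vartheta_r(i)=\min\{1,x_r(i)+\theta\},\qquad c_r(i)=\eps+C_1\vartheta_r(i).
\]
By (ii), $2\sum_rc_r(i)\le6\eps R+2C_1k\le8\eps R$. Given $\F_0$, let $\Pi_r$ be Poisson with mean $q(8\eps R-2\sum_{t>r}c_t(i))$ at site $i$.

Starting from $Y_0=\varnothing$, we construct $\F_0$-measurable sets $Y_r\subseteq X\setminus X_r$ such that
\begin{equation}\label{eq:level}
(X_{r-1}\cup Y_{r-1})+W_S+\Pi_{r-1}\preceq(X_r\cup Y_r)+W_S+\Pi_r.
\end{equation}
At level $r$, begin with $A=L_r\cup Y_{r-1}$ and $\Omega=[N]$. At each step choose a deterministic site $j\in\Omega$, as specified below, and delete it from $\Omega$. On each atom of $\F_r$, let $\Gcal_j$ be the family of all values of $A$ that contain $j$ and satisfy \eqref{eq:good} with $\vartheta=\vartheta_r(j)$. Delete $j$ from $A$ when $A\in\Gcal_j$. Stop as soon as $\E|L_r\cap\Omega|<\eta_rn$, where $\eta_r$ is chosen below, and let $Y_r$ be the final $A$.

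The set $X_r$ and the intensity of $\Pi_{r-1}$ are constant on each atom of $\F_r$. So Proposition~\ref{prop:site} applies on each atom at each step. Each site is used at most once in a level, and \eqref{eq:level} follows. Each point of $X$ is deleted at most once in all, so the errors over all levels sum to at most $\delta$.

It remains to keep $Y_r$ small. Let $d$ be as in Section~\ref{sec:few}. Proposition~\ref{prop:few} and Markov's inequality give
\[
\sum_{j\in\Omega}\Pp(j\in L_r,\ A\notin\Gcal_j)\le n\,\varpi(d),\qquad\varpi(d)=C\bigl(\zeta'+d\ln(e/d)\bigr),
\]
where $\zeta'\to0$ as $\zeta\to0$ and $w\to\infty$. Before stopping we can therefore choose $j$ with $\Pp(j\in L_r)>0$ for which $d$ increases by at most
\[
\frac{\varpi(d)}{\eta_r}\cdot\frac{\Pp(j\in L_r)}n.
\]
The second factors sum to at most $1$, and $\varpi$ is increasing on $[0,1]$. Hence $d$ stays below the value at time $1$ of the solution of $\dot d=\varpi(d)/\eta_r$ started at $\E|Y_{r-1}|/n$, as long as that value is below $1$.

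Since $\int_0\frac{dt}{t\ln(e/t)}=\infty$, this value tends to $0$ as the initial value and $\zeta'$ tend to $0$. Put $\eta_R=2^{-R-1}$. Choose $\eta_{R-1},\dots,\eta_0>0$ in turn, and then $\zeta'$, so that an initial value at most $2\eta_{r-1}$ leads to a value at most $\eta_r$. By induction $\E|Y_r|\le2\eta_rn$. The set $X'=X_R\cup Y_R$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Replace each site by $m$ copies and each point of $J$ by an independent uniform copy. This divides $q$ by $m$, and it preserves the problem under projection. So we may assume that $q$ is as small as we like.

Suppose first that $J$ is $e^{-\eps}q$-spread. A random subset of a spread set is spread, so we may apply Proposition~\ref{prop:round} repeatedly. After $\lceil S/((R-1)\ln2)\rceil$ rounds, the remaining set has expected size at most $e^{-S}\E|J|$, and we discard it. For large $S$ the added intensity is at most $25\eps S$. The total error is at most $3e^{-(1-3\eps)S}\E|J|$. For a $q$-spread $J$, apply this with $e^\eps q$ and $e^{-\eps}S$ in place of $q$ and $S$. Since $\eps$ is arbitrary, the theorem follows.
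\end{proof}

To pass from spread measures to covers, we need only a crude rounding lemma. A \emph{fractional cover} of $\mathcal H$ is a function $\lambda\ge0$ with $\sum_{I\subseteq J}\lambda_I\ge1$ for all $J\in\mathcal H$. Its weight at $q$ is $\sum_I\lambda_Iq^{|I|}$.

\begin{lemma}[Rounding at the same density]\label{lem:round}
If a family $\mathcal H$ of sets of size at most $\ell$ has a fractional cover of weight $c$ at $q$, then it has a cover of weight at most $13\ell^2c+1/8$ at $q$.
\end{lemma}

\begin{proof}
While some $T$ has $\sum_{I\supseteq T}\lambda_Iq^{|I\setminus T|}>1$, put $T$ in the cover and set $\lambda_I=0$ for all $I\supseteq T$. This uses weight at most $c$. Every $J\in\mathcal H$ that is not yet covered still has $\sum_{I\subseteq J}\lambda_I\ge1$.

Let $\mathcal I=\{I:\lambda_I\ge2^{-\ell-1}\}$. For an uncovered $J$, let $K(J)$ be the union of the members of $\mathcal I$ contained in $J$. It is a union of at most $\ell$ of them, and $\sum_{I\subseteq K(J)}\lambda_I\ge1/2$. For any $K$ with $|K|\le\ell$, summing over $T=I\cap K$ gives $\sum_{I\in\mathcal I}q^{|I\setminus K|}\le2^{2\ell+1}$. Hence the distinct sets $K(J)$ have total weight at most $(1+2^{2\ell+1})^\ell\le2^{4\ell^2}$.

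Choose each $I$ independently with probability $\min\{1,12\ell^2\lambda_I\}$, and then add each $K(J)$ that contains no chosen set. The expected weight is at most $12\ell^2c+2^{4\ell^2}e^{-6\ell^2}\le12\ell^2c+1/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kk}]
We may assume $q\le1$ and $\eps<1/10$. Put $\gamma=1/(104\ell^2)$ and $q'=e^\eps q$. Call $K$ a \emph{core} if $|K|\le\eps^{-1}\ln(1/\gamma)$ and there is a $q'$-spread $J$ with $|J|\le\ell$ and $K\cup J\in\Ucal$ almost surely. Let $\mathcal H$ consist of the minimal members of $\Ucal$ that contain no core.

We claim that $\mathcal H$ has a fractional cover of weight less than $\gamma$ at $q$. Otherwise, linear programming duality gives a measure $\nu$ on $\mathcal H$ of mass at least $\gamma$ with $\nu\{J\supseteq I\}\le q^{|I|}$ for all $I$. Let $K$ maximize $\nu\{J\supseteq K\}/q'^{|K|}$. The maximum lies between $\gamma$ and $e^{-\eps|K|}$. By maximality, $J\setminus K$ is $q'$-spread under $\nu(\cdot\mid J\supseteq K)$. So $K$ is a core contained in a member of $\mathcal H$, a contradiction.

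By Lemma~\ref{lem:round}, $\mathcal H$ has a cover of weight at most $1/4$. Since $q>q(\Ucal)$, every cover of the family of cores has weight more than $1/4$ at $q$, and hence more than $1/2$ at $2q$. In particular, cores exist.

We next show that $W_{\eps\ln\ell}$ contains a core with probability $1-o(1)$. This is trivial if $\varnothing$ is a core. Otherwise the Park--Pham theorem \cite{pp}, in the form stated in the introduction, shows that the threshold for containing a core is at most $Cq\ln\ln\ell$, where $C=C(\eps)$. If this bound is at most $1/2$, then $W_{2C\ln\ln\ell}$ contains a core with probability at least $1/2$, and $W_{\eps\ln\ell}$ provides $\omega(1)$ independent trials. If the bound exceeds $1/2$, then any fixed core $K$ fails to be contained with probability at most $|K|\ell^{-\eps q}=o(1)$.

Given such a core $K$, use a fresh Poisson configuration. Apply Theorem~\ref{thm:dom} with $q'$, with $S=(1+2\eps)\ln\ell$, and with $f(A)=\one_\Ucal(K\cup A)$. The error is $o(1)$. The total mean number of points per site is $(1+O(\eps))q\ln\ell$, and rescaling $\eps$ gives the first assertion. The second follows from $1-\ell^{-x}\le x\ln\ell$.
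\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
We use one step of the fragment argument of \cite{pp}. We may assume that the minimal members of $\Ucal$ have size at most $\ell$. Put $s=4^{1/\beta}K$, and let $W$ be the support of $W_s$. Let $T$ be a minimal subset of $J$ with $W\cup T\in\Ucal$.

By minimality, $T$ lies in every member of $\Ucal$ contained in $W\cup T$. So each value $Z$ of $W\cup T$ allows at most $2^\ell$ values $I$ of $T$. Each such pair has probability at most $\Pp(W=Z)(K/s)^{|I|}$. Hence $\Pp(|T|>\beta\ell)\le2^{-\ell}$.

Replace $T$ by $\varnothing$ when $|T|>\beta\ell$. Given $W$, the resulting set is $q$-spread, because it is a subset of $J$ of size at most $\beta\ell$. Apply Theorem~\ref{thm:dom} to it, with $f(A)=\one_\Ucal(W\cup A)$ and a fresh Poisson configuration.
\end{proof}

\section{Summary}

We have shown that the coupon collector is asymptotically the worst case, both for dominating a spread set by a product measure and for the gap between a threshold and its expectation threshold. The argument gives no useful rate for the $o(1)$ term. We do not know whether the exact inequality $\Pp(W_S\in\Ucal)\ge(1-e^{-S})^\ell$ holds whenever $\Ucal$ supports a $q$-spread measure on sets of size at most $\ell$.

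\section*{Statement of AI Usage}
This paper and its proofs were produced by an AI model. They have not been checked by a human.

\begin{thebibliography}{99}\small
\bibitem{alwz} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, \emph{Ann. of Math.} 194 (2021).
\bibitem{bell} T. Bell, The Park--Pham theorem with optimal convergence rate, \emph{Electron. J. Combin.} 30 (2023).
\bibitem{eldan} R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{fw} X. Fang and T. Wang, A note on a result of Chen Li: the thinning problem via the kernel method, arXiv:2609.18458.
\bibitem{fp} T. Fischer and Y. Person, Fractional vs.\ expectation thresholds: an exposition of a variation of OpenAI's proof of Talagrand's conjecture, arXiv:2612.46441.
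\bibitem{fknp} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).
\bibitem{jacod} J. Jacod, Multivariate point processes: predictable projection, Radon--Nikodym derivatives, representation of martingales, \emph{Z. Wahrsch. Verw. Gebiete} 31 (1975).
\bibitem{kahn} J. Kahn, Asymptotics for Shamir's problem, \emph{Adv. Math.} 422 (2023).
\bibitem{kk} J. Kahn and G. Kalai, Thresholds and expectation thresholds, \emph{Combin. Probab. Comput.} 16 (2007).
\bibitem{kl} B. Klartag and J. Lehec, Poisson processes and a log-concave Bernstein theorem, arXiv:1802.04176.
\bibitem{kz} A. Kupavskii and D. Zakharov, Spread approximations for forbidden intersections problems, \emph{Adv. Math.} 445 (2024).
\bibitem{li} C. Li, On $p$-spread measures, arXiv:2609.08967.
\bibitem{lss} T. Liggett, R. Schonmann and A. Stacey, Domination by product measures, \emph{Ann. Probab.} 25 (1997).
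\bibitem{mnsz} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.
\bibitem{openai} OpenAI, Integral and fractional expectation thresholds are equivalent, preprint (2026), github.com/openai/math.
\bibitem{pv} B. Park and J. Vondr\'ak, A simple proof of the nonuniform Kahn--Kalai conjecture, \emph{SIAM J. Discrete Math.} 38 (2024).
\bibitem{pp} J. Park and H. T. Pham, A proof of the Kahn--Kalai conjecture, \emph{J. Amer. Math. Soc.} 37 (2024).
\bibitem{talagrand} M. Talagrand, Are many small sets explicitly small?, \emph{Proc. 42nd STOC} (2010).
\bibitem{tv} P. Tran and V. Vu, A short proof of Kahn--Kalai conjecture, \emph{Electron. J. Combin.} 31 (2024).
\bibitem{tran} T. Tran, Fractional expectation thresholds and the ``second'' Kahn--Kalai conjecture, arXiv:2609.20546.
\end{thebibliography}
\end{document}
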